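\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{Large time behavior of rigid bodies of arbitrary shape\\ in a viscous incompressible fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\hrule

\begin{abstract}
We consider finitely many rigid bodies of arbitrary shape moving freely in a Navier--Stokes fluid which fills the rest of $\R^d$, $d=2,3$. For weak solutions of any size satisfying the strong energy inequality, we show that the energy tends to zero and we determine its optimal decay rate. If the initial momentum is integrable, with integral $P$, the velocity of every body is $\frac{d-1}{d}(4\pi\nu t)^{-\frac d2}P+o(t^{-\frac d2})$. Hence the bodies travel a finite distance when $d=3$, while for $d=2$ and $P\neq0$ they escape to infinity like $\frac{P}{8\pi\nu}\log t$. To our knowledge, the planar question was open even for one disk with small data, and the answer in space was known only for one body with small data.
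\end{abstract}

\vspace*{10pt}
\tableofcontents

\section{Introduction}
This paper concerns the free motion of $N\geq1$ rigid bodies $S_1(t),\dots,S_N(t)$ in a viscous incompressible fluid in $\R^d$, $d=2,3$:
\begin{align}\label{eq0}
\left\{
\begin{array}{ll}
u_t+(u\cdot\nabla)u-\nu\Delta u+\nabla p=0,\quad \dv u=0 &\text{in }\R^d\setminus\bigcup_i\overline{S_i(t)},\\[1ex]
u=h_i'+\Omega_i(x-h_i) &\text{on }\overline{S_i(t)},\\[1ex]
m_ih_i''=\int_{\partial S_i(t)}\Sigma\mathbf n\,dS,\\[1ex]
\frac d{dt}\int_{S_i(t)}\rho\,(x-h_i)\wedge u\,dx=\int_{\partial S_i(t)}(x-h_i)\wedge\Sigma\mathbf n\,dS,\\[1ex]
u|_{t=0}=u_0,\quad h_i(0)=h_i^0,\quad Q_i(0)=I.
\end{array}
\right.
\end{align}
Here $\nu>0$ is the viscosity, $\Sigma=\nu(\nabla u+\nabla u^T)-pI$ is the stress, and the unit normal $\mathbf n$ points into the fluid. The $i$-th body has mass $m_i$, center of mass $h_i(t)$, orientation $Q_i(t)\in SO(d)$ and angular velocity $\Omega_i=Q_i'Q_i^T$. The density $\rho$ equals $1$ in the fluid and is carried along by the bodies:
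\begin{align}\label{rho}
S_i(t)=h_i(t)+Q_i(t)(S_i^0-h_i^0),\qquad \rho\big(t,h_i(t)+Q_i(t)(y-h_i^0)\big)=\rho_0(y)\quad(y\in S_i^0).
\end{align}
No external force acts, so one expects the motion to die out. We ask how fast this happens, and whether the bodies stop at a finite distance or go to infinity.

The existence theory for \eqref{eq0} is well developed. D. Serre \cite{Serre} constructed global weak solutions for one body in $\R^3$. In the plane, global strong solutions were obtained by T. Takahashi and M. Tucsnak \cite{TT} for a disk, and by P. Cumsille and T. Takahashi \cite{CT} for a general shape. L. Sabbagh \cite{Sabbagh} treated several disks. In a bounded container, weak solutions which allow contacts are due to J. A. San Mart\'in, V. Starovoitov and M. Tucsnak \cite{SST} for $d=2$ and to E. Feireisl \cite{Feireisl} for $d=3$.

Since the work of B. J. Alder and T. E. Wainwright \cite{AW}, physicists have expected the velocity of an immersed particle to have a long time tail of order $t^{-\frac d2}$; see \cite{HM} for the linearized theory. For simplified models without pressure, the trajectory was determined by J. L. V\'azquez and E. Zuazua \cite{VZ} and by A. Munnier and E. Zuazua \cite{MZ}. For one disk in the plane, S. Ervedoza, M. Hillairet and C. Lacave \cite{EHL} found the $t^{-1}$ tail of the linearized system and proved decay estimates for small solutions of \eqref{eq0}. G. Ferriere and M. Hillairet \cite{FH} extended these estimates to large data. The nonlinear bounds are not integrable in time and do not decide whether the disk stops. In $\R^3$, S. Ervedoza, D. Maity and M. Tucsnak \cite{EMT} proved that a ball stops at a finite distance if the data are small and belong to $L^q$ with $q<\frac32$. One body of arbitrary shape in $\R^3$ was studied by G. P. Galdi \cite{Galdi} and by D. Maity and M. Tucsnak \cite{MT}, again for small data.

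We answer both questions for $d=2,3$, with no restriction on the shape or the number of the bodies, or on the size of the data. The decay results for \eqref{eq0} just quoted are proved in a frame attached to the body. For a general shape this produces an unbounded coefficient or a quasilinear problem, and for several bodies there is no such frame. We stay in the fixed frame and use the Fourier splitting method of M. Schonbek \cite{Schonbek}. Our decay theorem is the counterpart for \eqref{eq0} of the theorem of M. Wiegner \cite{Wiegner} and of its converse by Z. Skal\'ak \cite{Skalak}; see \cite{BPP} for a recent account.

The obstacle is the low frequency estimate. Seen from the fluid, the bodies act as a force which the energy does not control. Z. Luo, W. Luo and Z. Yin \cite{LLY} met a similar obstacle with the polymer stress of the FENE dumbbell model. Their idea is to estimate the low frequencies of the fluid and of the immersed phase together, so that the coupling terms cancel, and then to run the splitting and a bootstrap, with an absorption step for $d=2$. A related cancellation was used for compressible fluids in \cite{HHW}. We apply this idea to the total momentum
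$$M=\PP(\rho u),$$
where $\PP$ is the Leray projector of $\R^d$. In the equation for $M$ the force on a body cancels its reaction on the fluid, so that formally
\begin{align}\label{formal}
\hat M_t+\nu|\xi|^2\hat M=O(|\xi|).
\end{align}
To prove a quantitative form of \eqref{formal}, we test \eqref{eq0} with low frequency solutions of the heat equation, modified so as to be constant near each body. The modification is the one used for small bodies by E. Feireisl, A. Roy and A. Zarnescu \cite{FRZ}. Its cost involves only derivatives of the test function, and it is insensitive to shapes, rotations and contacts. The same test functions give a relative energy inequality, as in proofs of weak--strong uniqueness. Using it on two time scales, we identify the velocities of the bodies with no regularity beyond the energy class.

Section 2 contains the notion of solution, the test functions and the main results. The decay of the velocity field is proved in Section 3, and the motion of the bodies is determined in Section 4.

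\section{Preliminaries and main results}
We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and the scalar product of $L^2(\R^d)$, and $L^2_\sigma$ for the divergence free fields in $L^2$. We set $\hat f(\xi)=\int e^{-ix\cdot\xi}f\,dx$. The projector $\PP$ has the symbol $\PP(\xi)=I-\xi\otimes\xi/|\xi|^2$, and $\Pi_r$ is the multiplier with symbol $1_{\{|\xi|\leq r\}}$. Throughout,
$$n=\frac d2+1,\qquad \ell(t)=\log(e+t)\ \text{ if }d=2,\qquad \ell(t)=1\ \text{ if }d=3.$$
Constants $C$ may depend on the solution under study, but not on time, frequency cut-offs or test functions.

The data are always as follows. The sets $S_i^0$ are nonempty, bounded, connected, open and pairwise disjoint. The density $\rho_0$ is measurable, lies between two positive constants, and equals $1$ outside $\bigcup_iS_i^0$. The velocity $u_0\in L^2_\sigma$ is a rigid motion on each $S_i^0$. We put
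$$M_0=\PP(\rho_0u_0),\qquad E(t)=\frac12\int\rho|u|^2dx,\qquad D(t)=\nu\|\nabla u(t)\|^2.$$
The energy $E$ includes that of the bodies and is comparable to $\|u\|^2$. The weak formulation below is that of \cite{SST,Feireisl}, written in $\R^d$.

\begin{defi}\label{def}
A weak solution of \eqref{eq0} consists of locally Lipschitz maps $h_i,Q_i$ on $[0,\infty)$ with the prescribed initial values, and of a field $u\in L^\infty(0,\infty;L^2_\sigma)$ with $\nabla u\in L^2(0,\infty;L^2)$, such that the following holds with $S_i(t)$ and $\rho$ given by \eqref{rho}.

(i) The open sets $S_i(t)$ are pairwise disjoint, and $u=h_i'+\Omega_i(x-h_i)$ on $S_i(t)$ for a.e. $t$.

(ii) For each divergence free $\Phi\in C_c^\infty([0,\infty)\times\R^d)$ with $\nabla\Phi+\nabla\Phi^T=0$ near $\{(t,x):x\in\bigcup_i\overline{S_i(t)}\}$,
\begin{align}\label{weak}
\int_0^\infty\!\!\int\big(\rho u\cdot\Phi_t+\rho u\otimes u:\nabla\Phi-\nu\nabla u:\nabla\Phi\big)dxdt+\int\rho_0u_0\cdot\Phi(0)dx=0.
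\end{align}
It is called admissible if there are $A\geq0$ and a set $G\subset[0,\infty)$ of full measure, containing $0$, such that
\begin{align}\label{energy}
E(t)+\int_s^tD\,d\tau\leq E(s)+Ae^{-s}\qquad\text{for all }s<t\text{ in }G.
\end{align}
\end{defi}

For $A=0$, \eqref{energy} is the usual strong energy inequality. We allow $A>0$ for the sake of Corollary \ref{exist}. After removing a null set from $G$, we may assume that each $t\in G\setminus\{0\}$ is a Lebesgue point of $t\mapsto\rho u\in L^2$ at which $u(t)\in H^1$ and (i) holds. \emph{All pointwise statements and limits concerning $u$, $E$, $h_i'$ and $\Omega_i$ refer to $t\in G$.}

Fix $R$ such that $S_i^0\subset B(h_i^0,R)$ for all $i$. For $h=(h_1,\dots,h_N)\in(\R^d)^N$ let
$$a_j=2\cdot5^{N-j}R,\qquad O_h=\bigcup_{i=1}^N\overline{B(h_i,2a_1)},$$
and along a solution let $O(t)=O_{h(t)}$ and $\lambda(t)=\|u(t)\|_{L^2(O(t))}$. The measure of $O_h$ is bounded independently of $h$.

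\begin{lemm}\label{local}
For $f\in H^1$, $t\geq1$ and any $h$,
\begin{align}\label{loc1}
\|\Pi_1f\|_{L^\infty}+\|f\|_{L^2(O_h)}\leq C\big(t^{-\frac12}\|f\|+\ell(t)^{\frac12}\|\nabla f\|\big).
\end{align}
For an admissible weak solution, $t\in G\setminus\{0\}$ and a Lipschitz field $\phi$,
\begin{align}\label{loc2}
|h_i'(t)-\phi(h_i(t))|+|\Omega_i(t)|\leq C\big(\|u(t)-\phi\|_{L^2(O(t))}+\|\nabla\phi\|_{L^\infty}\big).
\end{align}
In particular $|h'|\leq C\lambda\leq CE^{\frac12}$.
\end{lemm}
\begin{proof}
By the Cauchy--Schwarz inequality, the integral of $|\hat f|$ over $|\xi|\leq t^{-1/2}$ is at most $Ct^{-d/4}\|f\|$. Its integral over $t^{-1/2}\leq|\xi|\leq1$ is at most $C\ell(t)^{1/2}\|\nabla f\|$. Since $\|f-\Pi_1f\|\leq\|\nabla f\|$, \eqref{loc1} follows.

All norms on the space of rigid motions are equivalent, and $S_i(t)$ is congruent to $S_i^0$. Hence the left side of \eqref{loc2} is at most $C\|u(t)-\phi(h_i(t))\|_{L^2(S_i(t))}$, which gives \eqref{loc2}.
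\end{proof}

The next lemma makes a divergence free field constant near the bodies, uniformly in their positions. The device of composing cut-offs with geometrically decreasing radii comes from \cite{FRZ}.

\begin{lemm}\label{freeze}
There are linear operators $T_h$ on smooth divergence free fields such that $T_h\phi$ is divergence free, smooth in $(h,x)$, constant on each ball $B(h_i,2R)$ and equal to $\phi$ outside $O_h$. Moreover, with $C$ independent of $h$,
\begin{align}\label{Tbound}
\|T_h\phi-\phi\|_{W^{1,\infty}}\leq C\|\nabla\phi\|_{L^\infty},\qquad\|\nabla_hT_h\phi\|_{L^\infty}\leq C\|\nabla\phi\|_{W^{1,\infty}}.
\end{align}
\end{lemm}
\begin{proof}
We start with one ball $B(z,a)$. Put $y=x-z$, $\tilde\phi(y)=\phi(z+y)-\phi(z)$ and
$$\Psi_{jk}(y)=\int_0^1\sigma^{d-2}\big(\tilde\phi_j(\sigma y)y_k-\tilde\phi_k(\sigma y)y_j\big)d\sigma.$$
Since $\dv\phi=0$, we have $\sum_k\partial_k\Psi_{jk}=\int_0^1\frac d{d\sigma}\big(\sigma^{d-1}\tilde\phi_j(\sigma y)\big)d\sigma=\tilde\phi_j$. Choose $\zeta\in C_c^\infty(B(0,2a))$ equal to $1$ on $B(0,a)$, and define
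$$(T^a_z\phi)_j=\phi_j-\sum_k\partial_k(\zeta\Psi_{jk})=\phi_j-\zeta\tilde\phi_j-\sum_k\Psi_{jk}\partial_k\zeta.$$
This field is divergence free because $\Psi$ is antisymmetric. It equals $\phi(z)$ on $B(z,a)$ and $\phi$ outside $B(z,2a)$. If $\phi$ is constant on $B(z,2a)$, then $T_z^a\phi=\phi$. The formula and the translation identity $\partial_{z_l}T_z^a\phi=T_z^a\partial_l\phi-\partial_lT_z^a\phi$ give
\begin{align}\label{one}
\|T_z^a\phi-\phi\|_{W^{k+1,\infty}}\leq C\|\nabla\phi\|_{W^{k,\infty}}\quad(k=0,1),\qquad
\|\nabla_zT_z^a\phi\|_{W^{1,\infty}}\leq C\|\nabla\phi\|_{W^{1,\infty}}.
\end{align}

Now let $\phi^0=\phi$, $\phi^j=T^{a_j}_{h_j}\phi^{j-1}$ and $T_h\phi=\phi^N$. By \eqref{one}, each factor is bounded for the norm of $W^{1,\infty}$ and for the seminorms $\|\nabla\cdot\|_{W^{k,\infty}}$, $k=0,1$. Thus \eqref{Tbound} follows from \eqref{one} and the product rule.

It remains to check that $\phi^j$ is constant on $B(h_i,a_j)$ for $j\geq i$, since $a_N=2R$. This holds for $j=i$. Assume it for $j-1$, and recall that $a_{j-1}=5a_j$. If $|h_j-h_i|\leq3a_j$, then $B(h_j,2a_j)\subset B(h_i,a_{j-1})$, so $\phi^j=\phi^{j-1}$. Otherwise $B(h_j,2a_j)$ does not meet $B(h_i,a_j)$, so $\phi^j=\phi^{j-1}$ on the latter ball. In both cases the assertion holds for $j$.
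\end{proof}

We call $\phi(t)=e^{\pm\nu t\Delta}\psi$, with $\psi=\Pi_1\psi\in L^2_\sigma$, a forward ($+$) or backward ($-$) \emph{caloric field}. It is defined for all $t\in\R$. Given such a field, we write
$$g_k(t)=\|\nabla^k\phi(t)\|_{L^\infty},\qquad\Phi(t)=T_{h(t)}\phi(t),\qquad F=\rho\Phi_t-\phi_t.$$
Bernstein's inequality gives $g_{k+1}\leq Cg_k$ and $g_1\leq C\|\nabla\phi\|$.

\begin{lemm}\label{test}
Consider an admissible weak solution and a caloric field $\phi$. Then $\Phi-\phi$ and $F$ vanish outside $O(t)$, $\nabla\Phi=0$ wherever $\rho\neq1$, and
\begin{align}\label{cost}
\|\Phi-\phi\|_{W^{1,\infty}}\leq Cg_1,\qquad\|F\|_{L^\infty}\leq C(g_2+\lambda g_1)\quad\text{for a.e. }t,
\end{align}
the first bound being valid for every $t$. For $s<t$ in $G$,
\begin{align}\label{identity}
\langle\rho u,\Phi\rangle\Big|_s^t=\int_s^t\!\!\int\big(\rho u\cdot\Phi_\tau+u\otimes u:\nabla\Phi-\nu\nabla u:\nabla\Phi\big)dxd\tau.
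\end{align}
\end{lemm}
\begin{proof}
We have $F=(\rho-1)\phi_t+\rho(T_h\phi_t-\phi_t)+\rho(h'\cdot\nabla_h)T_h\phi$ and $\phi_t=\pm\nu\Delta\phi$. So the first assertions follow from Lemmas \ref{local} and \ref{freeze}.

Let $\vartheta\in C_c^\infty([0,\infty))$. Approximate $\phi$ in $C^1_{loc}(\R;H^4)$ by smooth divergence free fields $\phi^m$ with compact support in $x$. Approximate $h$ in $W^{1,1}_{loc}([0,\infty))$, hence locally uniformly, by smooth maps $h^k$. For large $k$, the field $\vartheta T_{h^k}\phi^m$ is constant in $x$ on each $B(h_i(t),\frac32R)$, so it is allowed in \eqref{weak}. Let $k\to\infty$, using the smooth dependence of $T_h\phi^m$ on $h$. Then let $m\to\infty$, using \eqref{Tbound} and $H^4\subset W^{2,\infty}$. This gives \eqref{weak} for $\vartheta\Phi$. Finally let $\vartheta\to1_{[s,t]}$. Since $\Phi$ is continuous in time with values in $L^2$, and positive elements of $G$ are Lebesgue points of $\rho u$, we obtain \eqref{identity}.
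\end{proof}

The following known results are used only to show that admissible solutions exist for large data. They are proved after a change of variables which fixes the body, and we state them in the original frame.

\begin{theo}\label{known}
Let $N=1$ and let the body be homogeneous with smooth boundary.

(i) \cite{CT} If $d=2$ and $u_0\in H^1$, then \eqref{eq0} has a unique global strong solution. It satisfies the energy equality.

(ii) \cite{Serre} If $d=3$, then for every $u_0$ there is a weak solution which is weakly continuous in $L^2$ in the frame of the body and satisfies $E(t)+\int_0^tD\,d\tau\leq E(0)$ for all $t\geq0$.
\end{theo}

\begin{coro}\label{exist}
In both cases of Theorem \ref{known} there exists an admissible weak solution.
\end{coro}
\begin{proof}
Only (ii) needs a proof. We restart the solution whenever it has lost energy, a device also used to reduce energy defects for the Euler equations \cite{FJL}. The function $H(t)=E(t)+\int_0^tD\,d\tau$ is lower semicontinuous. Let $t_0=0$, and suppose that we have a weakly continuous solution with $H\leq H(t_k)$ on $[t_k,\infty)$. The set
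$$\{s\geq t_k:\ H(s)+e^{-s}\leq H(t_k)\}$$
is closed and does not contain $t_k$. If it is empty, put $t_{k+1}=\infty$ and stop. Otherwise let $t_{k+1}$ be its minimum, and replace the solution after $t_{k+1}$ by one given by Theorem \ref{known} with the state at $t_{k+1}$ as datum. By weak continuity the result is a weak solution, and $H\leq H(t_{k+1})$ on $[t_{k+1},\infty)$.

Since $\sum_{k\geq1}e^{-t_k}\leq E(0)$, either the process stops or $t_k\to\infty$. For the resulting solution, $s\in[t_k,t_{k+1})$ and $t>s$, we have $H(t)\leq H(t_k)<H(s)+e^{-s}$. This is \eqref{energy} with $A=1$.
\end{proof}

The decay rate is governed by the following condition on the data:
\begin{align}\label{Ha}
\|\Pi_rM_0\|^2\leq Cr^{2\alpha}\qquad\text{for }0<r\leq1.
\end{align}
If $u_0\in L^q$ with $1\leq q<2$, the Hausdorff--Young inequality gives \eqref{Ha} with $\alpha=d(\frac1q-\frac12)$. We now state the two main theorems.

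\begin{theo}\label{th1}
Let $d\in\{2,3\}$ and $N\geq1$. Every admissible weak solution of \eqref{eq0} has the following properties.

(i) $\|u(t)\|\to0$ as $t\to\infty$.

(ii) For $0<\alpha\leq\frac d2+1$, the bound $\|u(t)\|^2\leq C(1+t)^{-\alpha}$ holds if and only if \eqref{Ha} holds. In particular, $\|u(t)\|\leq C(1+t)^{-\frac d4}$ if $u_0\in L^1$.

(iii) If \eqref{Ha} holds with $0<\alpha\leq\frac d2$, and $\delta=\min\{2\alpha,\alpha+1\}$, then for $t\geq1$
$$\|u(t)-e^{\nu t\Delta}M_0\|^2+\int_t^\infty\|\nabla(u(s)-e^{\nu s\Delta}M_0)\|^2ds\leq C\ell(t)^2t^{-\delta}.$$
\end{theo}

\begin{theo}\label{th2}
Let $d\in\{2,3\}$ and $N\geq1$. For every admissible weak solution of \eqref{eq0} and $i=1,\dots,N$, the following holds.

(i) If \eqref{Ha} holds for some $\alpha>\frac12$, then $Q_i(t)$ has a limit $Q_i^\infty$. If moreover $d=3$, then $\int_0^\infty|h_i'|dt<\infty$. For $d=3$ this covers all $u_0\in L^q$ with $1\leq q<\frac32$.

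(ii) Assume that $\hat M_0=\PP(\xi)\hat f_0$ with $f_0\in L^1$, and let $P=\int f_0dx$. Then, as $t\to\infty$,
\begin{align}\label{tail}
t^{\frac d2}h_i'(t)\to\frac{d-1}d\,\frac P{(4\pi\nu)^{d/2}},\qquad t^{\frac d2}\Omega_i(t)\to0,\qquad t^{\frac d2}E(t)\to\frac{d-1}{2d}\,\frac{|P|^2}{(8\pi\nu)^{d/2}}.
\end{align}

(iii) If also $|x|f_0\in L^1$, then there is $h_i^\infty\in\R^d$ such that
\begin{align}
h_i(t)&=\frac P{8\pi\nu}\log t+h_i^\infty+O\big(t^{-\frac12}(\log t)^{\frac32}\big)&&\text{if }d=2,\label{path2}\\
h_i(t)&=h_i^\infty-\frac P{6(\pi\nu)^{3/2}}\,t^{-\frac12}+O\big(t^{-\frac34}\big)&&\text{if }d=3.\label{path3}
\end{align}
\end{theo}

\begin{rema}
By \eqref{tail}, the rates $t^{-\frac d4}$ for $\|u\|$ and $t^{-\frac d2}$ for $|h_i'|$ are attained whenever $P\neq0$. If $u_0\in L^1$, one may take $f_0=\rho_0u_0$. An integrable divergence free field has mean zero, so for homogeneous bodies
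$$P=\sum_i(m_i-|S_i^0|)\,h_i'(0).$$
For a disk, \eqref{tail} thus agrees with the linear theory of \cite{EHL}. Consider one homogeneous body in the plane, with $u_0$ compactly supported and $h_1'(0)\neq0$. It escapes in the direction of $h_1'(0)$ if it is denser than the fluid, and in the opposite direction if it is less dense. It stops at a finite distance exactly when the two densities agree.
\end{rema}

\begin{rema}
For $N\geq2$ we prove no existence theorem. The results apply to every admissible weak solution, whether or not contacts occur. The leading terms in \eqref{path2} and \eqref{path3} do not depend on $i$, so in the setting of (iii) the relative positions and the orientations of the bodies converge in both dimensions.
\end{rema}

\section{The $L^2$ decay rate}
From now on we fix an admissible weak solution. Recall that $M=\PP(\rho u)$, and set
$$Y(t)=\sup_{\tau\in G,\ \tau\geq t}E(\tau)+\int_t^\infty D\,d\tau,\qquad J(t)=\int_0^t\big(E+D^{\frac12}\big)d\tau.$$
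The function $Y$ is bounded and nonincreasing. By \eqref{energy},
\begin{align}\label{YE}
E(s)\leq Y(s)\leq2E(s)+2Ae^{-s}\qquad(s\in G).
\end{align}
Also $\int_t^{2t}(E+D^{1/2})d\tau\leq tY(t)+(tY(t))^{1/2}$. Summing over dyadic intervals, we see that a bound $Y(t)\leq Ct^{-\beta}$ with $\beta\geq0$ implies, for $t\geq1$,
\begin{align}\label{J}
J(t)\leq Ct^{1-\beta}\ \text{ if }\beta<1,\qquad J(t)\leq C\log(e+t)\ \text{ if }\beta=1,\qquad J(t)\leq C\ \text{ if }\beta>1.
\end{align}

We begin with the rigorous form of \eqref{formal}.

\begin{prop}\label{pro1}
Let $0<r\leq1$ and $\kappa(\sigma)=\min\{r,(1+\sigma)^{-\frac12}\}$. For $s\in G$,
\begin{align}\label{low1}
\|\Pi_r(M(s)-e^{\nu s\Delta}M_0)\|&\leq Cr^n\lambda(s)+C\kappa(s)^n\\ \notag
&\quad+C\int_0^s\Big(\kappa(s-\tau)^n\big(E+D^{\frac12}\big)(\tau)+\kappa(s-\tau)^{n+1}\lambda(\tau)\Big)d\tau.
\end{align}
Consequently, for $s\in G$ and $t\geq s$,
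\begin{align}\label{low2}
\|\Pi_r(M(s)-e^{\nu s\Delta}M_0)\|\leq Cr^n\big(1+r^2t+J(t)\big).
\end{align}
\end{prop}
\begin{proof}
Let $\psi=\Pi_r\psi\in L^2_\sigma$ with $\|\psi\|=1$, and take the backward caloric field $\phi(\tau)=e^{\nu(s-\tau)\Delta}\psi$. For $0\leq\tau\leq s$,
$$g_k(\tau)\leq C\Big(\int_{|\xi|\leq r}|\xi|^{2k}e^{-2\nu(s-\tau)|\xi|^2}d\xi\Big)^{\frac12}\leq C\kappa(s-\tau)^{\frac d2+k}.$$
We apply \eqref{identity} on $[0,s]$. By \eqref{cost}, its left side differs from $\langle M(s)-e^{\nu s\Delta}M_0,\psi\rangle$ by at most $C\lambda(s)g_1(s)+Cg_1(0)$. On the right side, $\langle u,\phi_\tau\rangle-\nu\langle\nabla u,\nabla\phi\rangle=0$. What remains of the space integral satisfies
$$\Big|\int\big(u\cdot F+u\otimes u:\nabla\Phi-\nu\nabla u:\nabla(\Phi-\phi)\big)dx\Big|\leq C\lambda g_2+C\big(E+D^{\frac12}\big)g_1,$$
by \eqref{cost} and $\lambda^2\leq CE$. The absence of $g_0$ from this bound is the cancellation of the interaction forces. Taking the supremum over $\psi$ gives \eqref{low1}. For \eqref{low2}, use $\kappa\leq r$, $\lambda\leq C$ and $r\lambda\leq C(r^2+E)$.
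\end{proof}

\begin{prop}\label{pro2}
We have $Y(t)\to0$ as $t\to\infty$. For $0<\alpha\leq n$, the bound $Y(t)\leq Ct^{-\alpha}$ is equivalent to \eqref{Ha}.
\end{prop}
\begin{proof}
Splitting the frequencies at $|\xi|=r$, we get
$$2E=\langle M,u\rangle=\langle\Pi_rM,u\rangle+\langle M,u-\Pi_ru\rangle\leq CE^{\frac12}\big(\|\Pi_rM\|+r^{-1}D^{\frac12}\big).$$
Hence $E\leq C\|\Pi_rM\|^2+Cr^{-2}D$. Let $\theta>0$, $t\geq\max\{\theta,1\}$ and $r^2=\theta/t$. We average the last inequality over $[\frac t2,t]$ and use \eqref{YE} and \eqref{low2}. This yields
\begin{align}\label{split}
Y(t)\leq\frac{C_0}\theta\int_{t/2}^tD\,d\tau+C_0\|\Pi_rM_0\|^2+C_0\theta^nt^{-n}\big(1+\theta+J(t)\big)^2+C_0e^{-\frac t2},
\end{align}
where $C_0$ does not depend on $\theta$ or $t$.

\emph{Decay to zero.} For fixed $\theta$, the first, second and last terms tend to zero as $t\to\infty$, because $D\in L^1(0,\infty)$ and $M_0\in L^2$. Since $J(t)\leq Ct$ and $n\geq2$, we obtain $\lim_{t\to\infty}Y(t)\leq C\theta^n$ with $C$ independent of $\theta$. Letting $\theta\to0$ shows that $Y(t)\to0$.

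\emph{A first rate.} Assume \eqref{Ha} and fix $\theta=2^5C_0$. For large $t$, \eqref{split} becomes
\begin{align}\label{rec}
Y(t)\leq2^{-5}Y(t/2)+Ct^{-\alpha}+Ct^{-n}(1+J(t))^2.
\end{align}
Let $\beta=\min\{\alpha,\frac34\}$ and $Z(t)=t^{-1}\int_0^tY\,d\tau$. Then $Z(t)\to0$ and $J(t)\leq tZ(t)+Ct^{1/2}$. Therefore
$$Y(t)\leq2^{-5}Y(t/2)+Ct^{-\beta}+C_1Z(t)^2.$$
Put $X(T)=\sup_{0<t\leq T}t^\beta Y(t)$, so that $Z(t)\leq4X(T)t^{-\beta}$ for $t\leq T$. Choose $t_1$ so large that the last display holds and $4C_1Z(t)\leq\frac14$ for $t\geq t_1$. Then $t^\beta Y(t)\leq\frac12X(T)+C$ for $t_1\leq t\leq T$. The same is true for $t\leq t_1$, as $Y$ is bounded. Thus $X(T)\leq C$ for all $T$, that is, $Y(t)\leq Ct^{-\beta}$.

\emph{Bootstrap.} The same supremum argument shows that, for $0<\beta\leq\frac52$, an inequality $Y(t)\leq2^{-5}Y(t/2)+Ct^{-\beta}$ for large $t$ implies $Y(t)\leq Ct^{-\beta}$. If $\alpha>\frac34$, then $J(t)\leq Ct^{1/4}$ by \eqref{J}, so \eqref{rec} gives $Y(t)\leq Ct^{-\min\{\alpha,3/2\}}$. If $\alpha>\frac32$, then $J$ is now bounded, and \eqref{rec} gives $Y(t)\leq Ct^{-\alpha}$.

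\emph{The converse.} Suppose that $Y(t)\leq Ct^{-\alpha}$. In each case of \eqref{J} we have $t^{-n}(1+J(t))^2\leq Ct^{-\alpha}$ for $t\geq1$. Given $r\leq1$, choose $t\in G\cap[r^{-2},2r^{-2}]$. By \eqref{low2},
$$\|\Pi_rM_0\|^2\leq e^{4\nu}\|\Pi_re^{\nu t\Delta}M_0\|^2\leq CE(t)+Ct^{-n}(1+J(t))^2\leq Cr^{2\alpha},$$
which is \eqref{Ha}.
\end{proof}

In view of \eqref{YE}, this proves parts (i) and (ii) of Theorem \ref{th1}. Part (iii) requires a relative energy inequality.

\begin{prop}\label{pro3}
There is $c_0>0$ with the following property. If $\phi$ is a forward caloric field, $s<t$ belong to $G$ and $\int_s^tg_1d\tau\leq c_0$, then
\begin{align}\label{rel}
&\|(u-\phi)(t)\|^2+\int_s^t\|\nabla(u-\phi)\|^2d\tau\\ \notag
&\qquad\leq C\Big(\|(u-\phi)(s)\|^2+e^{-s}+g_1(s)^2+\int_s^tg_1^2d\tau\Big)+C\Big(\int_s^t\big(g_2+g_0\|\nabla\phi\|\big)d\tau\Big)^2.
\end{align}
\end{prop}
\begin{proof}
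Let $V=u-\Phi$ and $\mathcal R=\frac12\int\rho|V|^2dx=E-\langle\rho u,\Phi\rangle+\frac12\langle\rho\Phi,\Phi\rangle$. Denote by $c_i(\tau)$ the value of $\Phi(\tau)$ on $B(h_i(\tau),2R)$. It is locally Lipschitz, and $\Phi_\tau=c_i'$ on $S_i(\tau)$ for a.e. $\tau$. Hence
$$\frac d{d\tau}\langle\rho\Phi,\Phi\rangle=\frac d{d\tau}\Big(\|\Phi\|^2+\sum_i(m_i-|S_i^0|)|c_i|^2\Big)=2\langle\rho\Phi,\Phi_\tau\rangle.$$
We combine this with \eqref{energy}, \eqref{identity} and $\langle(u\cdot\nabla)\Phi,\Phi\rangle=0$. For $t'\in G\cap(s,t]$ we find
$$\mathcal R(t')+\nu\int_s^{t'}\|\nabla V\|^2d\tau\leq\mathcal R(s)+Ae^{-s}-\int_s^{t'}\mathcal I\,d\tau,$$
where $\mathcal I=\langle\rho\Phi_\tau+(u\cdot\nabla)\Phi,V\rangle+\nu\langle\nabla\Phi,\nabla V\rangle$. Since $\phi_\tau=\nu\Delta\phi$,
$$\mathcal I=\langle F+(u\cdot\nabla)\Phi,V\rangle+\nu\langle\nabla(\Phi-\phi),\nabla V\rangle.$$
By \eqref{cost} and Bernstein's inequality,
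$$\|\Phi\|_{L^\infty}\leq Cg_0,\qquad\|\nabla\Phi\|_{L^\infty}\leq Cg_1,\qquad g_1+\|\nabla\Phi\|\leq C\|\nabla\phi\|,\qquad\lambda\leq\|V\|+Cg_0.$$
Writing $u=V+\Phi$ in the convection term, we deduce that
$$|\mathcal I|\leq\frac\nu2\|\nabla V\|^2+Cg_1^2+Cg_1\|V\|^2+C\big(g_2+g_0\|\nabla\phi\|\big)\|V\|.$$
Let $X$ be the supremum of $\|V(t')\|^2+\int_s^{t'}\|\nabla V\|^2d\tau$ over $t'\in G\cap[s,t]$. It is finite, and
$$X\leq C\Big(\|V(s)\|^2+e^{-s}+\int_s^tg_1^2d\tau\Big)+Cc_0X+CX^{\frac12}\int_s^t\big(g_2+g_0\|\nabla\phi\|\big)d\tau.$$
For small $c_0$, we absorb $X$ by Young's inequality. Finally $\|V-(u-\phi)\|_{H^1}\leq Cg_1$, and $g_1(t)\leq g_1(s)$ by the maximum principle. This gives \eqref{rel}.
\end{proof}

For the rest of the paper we write
$$w(t)=e^{\nu t\Delta}\Pi_1M_0,\qquad v=u-w.$$
Under \eqref{Ha}, a dyadic decomposition in $\xi$ and the $L^2$--$L^\infty$ estimate for the heat semigroup give
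\begin{align}\label{heat}
\|\nabla^kw(t)\|\leq Ct^{-\frac{\alpha+k}2},\qquad\|\nabla^kw(t)\|_{L^\infty}\leq Ct^{-\frac{\alpha+k}2-\frac d4}\qquad(t>0,\ k=0,1,2).
\end{align}

\begin{prop}\label{pro4}
Assume \eqref{Ha} with $0<\alpha\leq\frac d2$, and let $\delta=\min\{2\alpha,\alpha+1\}$. For $t\geq1$,
\begin{align}\label{v}
\|v(t)\|^2+\int_t^\infty\|\nabla v\|^2d\tau\leq C\ell(t)^2t^{-\delta}.
\end{align}
\end{prop}
\begin{proof}
It is enough to consider large $t$. We write $\ell=\ell(t)$ and first prove the averaged bound
\begin{align}\label{average}
\int_{t/2}^t\|v(s)\|^2ds\leq C\ell^2t^{1-\delta}.
\end{align}
By Proposition \ref{pro2} and \eqref{loc1},
\begin{align}\label{dyadic}
\int_{t/4}^t(E^2+D)d\tau\leq C(t^{1-2\alpha}+t^{-\alpha})\leq Ct^{1-\delta},\qquad\int_{t/4}^t\lambda^2d\tau\leq C\ell t^{-\alpha}\leq C\ell t^{1-\delta}.
\end{align}
Since $u-M=\PP((1-\rho)u)$, we have
$$\|v(s)\|\leq\|\nabla u(s)\|+C\lambda(s)+\|\Pi_1(M(s)-e^{\nu s\Delta}M_0)\|.$$
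We estimate the last term by \eqref{low1} with $r=1$, so that $\kappa(\sigma)=(1+\sigma)^{-1/2}$, and we cut the integral at $\tau=t/4$. For $s\in[\frac t2,t]$ and $\tau\leq\frac t4$ we have $\kappa(s-\tau)\leq2t^{-1/2}$ and $t^{-1/2}\lambda\leq C(t^{-1}+E)$. Therefore
\begin{align*}
\|v(s)\|&\leq C\big(D^{\frac12}+\lambda\big)(s)+Ct^{-\frac n2}(1+J(t))\\
&\quad+C\int_{t/4}^s\Big(\kappa(s-\tau)^n\big(E+D^{\frac12}\big)(\tau)+\kappa(s-\tau)^{n+1}\lambda(\tau)\Big)d\tau.
\end{align*}
By \eqref{J}, the quantity $t^{-n}(1+J(t))^2$ is bounded by $Ct^{-2\alpha}$ if $\alpha<1$, by $C\ell^2t^{-2}$ if $\alpha=1$, and by $Ct^{-n}\leq Ct^{-\alpha-1}$ if $\alpha>1$. In all cases it is at most $C\ell^2t^{-\delta}$. Moreover $\int_0^t\kappa^nd\sigma\leq C\ell$ and $\int_0^\infty\kappa^{n+1}d\sigma\leq C$. Young's convolution inequality and \eqref{dyadic} now give \eqref{average}.

Next we apply Proposition \ref{pro3} with $\phi=w$, between $s\in G\cap[\frac t2,t)$ and $t'\in G\cap[t,2t]$. By \eqref{heat}, $\int_{t/2}^{2t}g_1d\tau\leq Ct^{-\alpha/2}\leq c_0$. Using \eqref{heat} in the other terms of \eqref{rel}, we obtain
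$$\|v(t')\|^2+\int_t^{t'}\|\nabla v\|^2d\tau\leq C\|v(s)\|^2+Ct^{-\alpha-\frac d2}+Ct^{1-\frac d2-2\alpha}\leq C\|v(s)\|^2+Ct^{-\delta}.$$
After averaging in $s$, \eqref{average} bounds the right side by $C\ell^2t^{-\delta}$. Letting $t'$ range over $G\cap[t,2t]$ and summing over the intervals $[2^jt,2^{j+1}t]$, we arrive at \eqref{v}.
\end{proof}

For $t\geq1$, the $H^1$ norm of $e^{\nu t\Delta}M_0-w(t)$ decays exponentially. So Proposition \ref{pro4} gives part (iii), and Theorem \ref{th1} is proved.

\section{The trajectories of the bodies}
We now show that each body is asymptotically transported by the heat flow $w$. The first estimate is integrated in time and controls the positions.

\begin{prop}\label{pro5}
Assume \eqref{Ha} with $\frac12<\alpha\leq\frac d2$, and let $\delta=\min\{2\alpha,\alpha+1\}$. For $t\geq1$,
\begin{align}\label{int}
\int_t^\infty\big(|h_i'(s)-w(s,h_i(s))|+|\Omega_i(s)|\big)ds\leq C\ell(t)^{\frac32}t^{\frac{1-\delta}2}.
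\end{align}
\end{prop}
\begin{proof}
We use \eqref{loc2} with $\phi=w(s)$, then \eqref{loc1}, \eqref{v} and \eqref{heat}:
\begin{align*}
\int_t^{2t}\big(|h_i'-w(s,h_i)|+|\Omega_i|\big)^2ds&\leq C\int_t^{2t}\big(t^{-1}\|v\|^2+\ell(t)\|\nabla v\|^2+\|\nabla w\|_{L^\infty}^2\big)ds\\
&\leq C\ell(t)^3t^{-\delta}.
\end{align*}
Since $\delta>1$, the Cauchy--Schwarz inequality and a dyadic summation give \eqref{int}.
\end{proof}

For $\alpha=\frac d2$, \eqref{v} gives $\|v(t)\|\leq C\ell(t)t^{-\frac d4-\frac12}$, which is too weak to identify a velocity of size $t^{-\frac d2}$. We therefore use Proposition \ref{pro3} again, on a shorter interval and with a heat flow adapted to the solution at the start of that interval.

\begin{prop}\label{pro6}
Assume \eqref{Ha} with $\alpha=\frac d2$. For $t\geq1$,
\begin{align}\label{point}
|h_i'(t)-w(t,h_i(t))|+|\Omega_i(t)|\leq C\ell(t)^2t^{-\frac{3d}8-\frac12}.
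\end{align}
The right side is $o(t^{-\frac d2})$, because $d<4$.
\end{prop}
\begin{proof}
Let $t\in G$ be large, and put
$$\ell=\ell(t),\qquad L=t^{\frac d4}\leq\frac t2,\qquad\eta=\ell\,t^{-\frac{3d}8-\frac12}.$$
Here $\delta=n$ and $\eta^2=\ell^2t^{-n}/L$. By \eqref{v} there is $s\in G\cap(t-L,t)$ such that
$$\|\nabla v(s)\|+t^{-\frac12}\|v(s)\|\leq C\eta.$$
Define $z(\tau)=e^{\nu(\tau-s)\Delta}\Pi_1v(s)$ and the forward caloric field $\phi=w+z$. Then
$$\|(u-\phi)(s)\|=\|v(s)-\Pi_1v(s)\|\leq C\eta.$$
For $\tau\in[s,t]$, \eqref{loc1} and the estimates for the heat semigroup give
$$\|z\|_{L^\infty}\leq C\ell^{\frac12}\eta,\qquad\|\nabla z\|\leq C\eta,\qquad\|\nabla^kz\|_{L^\infty}\leq C\eta(1+\tau-s)^{-\frac d4-\frac{k-1}2}\quad(k=1,2).$$
Together with \eqref{heat}, these bounds show that $g_0\leq Ct^{-\frac d2}$ and $\|\nabla\phi\|\leq Ct^{-\frac d4-\frac12}$ on $[s,t]$. They also give
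\begin{align*}
\int_s^tg_1d\tau&\leq C\big(Lt^{-\frac{d+1}2}+L^{\frac12}\eta\big)\leq c_0,\\
g_1(s)^2+\int_s^tg_1^2d\tau&\leq C\big(Lt^{-d-1}+\ell\eta^2\big)\leq C\ell\eta^2,\\
\int_s^t\big(g_2+g_0\|\nabla\phi\|\big)d\tau&\leq C\big(Lt^{-\frac d2-1}+\ell\eta+Lt^{-\frac{3d}4-\frac12}\big)\leq C\ell\eta.
\end{align*}
Proposition \ref{pro3} yields $\|(u-\phi)(t)\|\leq C\ell\eta$. Since $g_1(t)\leq C\eta$ and $\|z(t)\|_{L^\infty}\leq C\ell^{1/2}\eta$, \eqref{point} follows from \eqref{loc2} applied to $\phi(t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
(i) Decreasing $\alpha$ if necessary, we may assume $\alpha\leq\frac d2$. Since $|Q_i'|=|\Omega_i|$, \eqref{int} shows that $Q_i$ converges. If $d=3$, then $\|w(t)\|_{L^\infty}\leq Ct^{-\frac\alpha2-\frac34}$ is integrable on $[1,\infty)$, so \eqref{int} gives $h_i'\in L^1(0,\infty)$.

(ii) Now $\hat M_0$ is bounded, so \eqref{Ha} holds with $\alpha=\frac d2$ and $\delta=n$. From \eqref{int} and $\|w(t)\|_{L^\infty}\leq Ct^{-\frac d2}$ we get
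\begin{align}\label{rough}
|h_i(t)|\leq C\ell(t).
\end{align}
By Fourier inversion and rescaling,
\begin{align}\label{inv}
t^{\frac d2}w(t,x)=\frac1{(2\pi)^d}\int_{|\xi|\leq\sqrt t}e^{ix\cdot\xi/\sqrt t}e^{-\nu|\xi|^2}\PP(\xi)\hat f_0(\xi/\sqrt t)\,d\xi.
\end{align}
The mean of $\PP(\xi)$ over the unit sphere is $\frac{d-1}dI$. By \eqref{rough} and dominated convergence,
$$t^{\frac d2}w(t,h_i(t))\to U:=\frac{d-1}d(4\pi\nu)^{-\frac d2}P.$$
With Proposition \ref{pro6}, this proves the first two limits in \eqref{tail}. In the same way, Plancherel's theorem gives
$$t^{\frac d2}\|w(t)\|^2\to\frac1{(2\pi)^d}\int e^{-2\nu|\xi|^2}|\PP(\xi)P|^2d\xi=\frac{d-1}d(8\pi\nu)^{-\frac d2}|P|^2.$$
We have $\|v(t)\|=o(t^{-\frac d4})$ by \eqref{v}, and $\int|\rho-1||w|^2dx\leq Ct^{-d}$. Hence $2E(t)=\|w(t)\|^2+o(t^{-\frac d2})$, and the third limit follows.

(iii) If $|x|f_0\in L^1$, then $|e^{ix\cdot\xi}\hat f_0(\xi)-P|\leq C(1+|x|)|\xi|$. By \eqref{inv} and \eqref{rough},
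$$|w(t,h_i(t))-t^{-\frac d2}U|\leq C\ell(t)t^{-\frac{d+1}2}.$$
Adding this to \eqref{int}, in which $\frac{1-\delta}2=-\frac d4$, we obtain
$$\int_t^\infty\big|h_i'(s)-s^{-\frac d2}U\big|ds\leq C\ell(t)^{\frac32}t^{-\frac d4}.$$
For $d=2$ we have $U=P/(8\pi\nu)$, and integration gives \eqref{path2}. For $d=3$ we have $\int_t^\infty s^{-3/2}U\,ds=\frac16(\pi\nu)^{-3/2}t^{-1/2}P$, which gives \eqref{path3}.
\end{proof}

\phantomsection
\addcontentsline{toc}{section}{\refname}
\end{document}
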